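# Supercritical dHYM solutions and Bridgeland stability in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Collins–Yau correspondence for line bundles, in its large-scaling form and in the supercritical range, on polarized projective manifolds of any dimension. A line bundle solves the supercritical deformed Hermitian–Yang–Mills equation if and only if its high powers are Bridgeland stable, locally uniformly in the rescaled Kähler parameter. The main step is a Kodaira-type lower bound for Harder–Narasimhan phases.

## 1. Introduction

Let $X$ be a connected smooth complex projective variety of dimension $n\ge2$, with a Kähler form $\omega$. The deformed Hermitian–Yang–Mills (dHYM, or Leung–Yau–Zaslow) equation asks for a real $(1,1)$-form $\alpha$ in a given class whose eigenvalues relative to $\omega$ satisfy
$$\sum_j\operatorname{arccot}\lambda_j=\theta .$$
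The pair $([\alpha],[\omega])$ is *supercritical* if there is a solution with $\theta\in(0,\pi)$.

Collins and Yau [CY] conjectured that solvability on a line bundle is equivalent to its Bridgeland stability. This is the mirror of the Thomas–Yau–Joyce conjecture. The equation is scale invariant and stability is not, and Collins and Shi [CS] showed that the equivalence fails at a fixed scale. Stoppa [St] and Fan [Fa] therefore study the *large-scaling* form, in which $(L,B,\omega)$ is replaced by $(L^k,kB,k\omega)$ with $k\gg0$.

**Previous results.** On surfaces, Fan proved the large-scaling correspondence for generic $\omega$, assuming the Arcara–Miles conjecture. Mäkelä [Ma] removed this assumption and settled the boundary case. In higher dimension, stability conditions were constructed only recently, by Li [Li]; see also [L+]. Xu [Xu] compares them with Gieseker stability for a fixed object at large volume, which is a different regime. To my knowledge, the correspondence was not known for general $X$ in any dimension $n\ge3$.

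**Results.** Fix an embedding $\iota:X\hookrightarrow\mathbb P=\mathbb P^d$ with hyperplane class $H$ and normal bundle $\mathcal N$. For $z=b+ia$ in the upper half-plane $\mathbb H$, Li constructs a stability condition $\sigma_{\mathbb P}(z)$. For $a\gg0$ it induces a stability condition $\sigma_X(z)$ with central charge
$$Z_z(F)=-\int_Xe^{-zH}\operatorname{td}(\mathcal N)^{-1}\operatorname{ch}(F).$$
On threefolds, for large rational parameters, its heart is the Bayer–Macrì–Toda double tilt [CF]. We write $\phi_z^\pm$ for the extreme Harder–Narasimhan (HN) phases. Skyscraper sheaves have phase $1$.

Let $\mathcal U\subset N^1(X)_{\mathbb R}\times\mathbb H$ be the set of $(\ell,b+ia)$ such that $(\ell-bH,aH)$ is supercritical, and let $\theta(\ell,z)$ be the angle. The set $\mathcal U$ is invariant under scaling. By the implicit function theorem, it is open and $\theta$ is continuous.

**Theorem A.** *Let $L_k$ be line bundles with $c_1(L_k)/k\to\ell$, for instance $L_k=L^k$. For $z_0\in\mathbb H$, the following are equivalent.*

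1. *$(\ell,z_0)\in\mathcal U$.*
2. *There are a neighbourhood $U$ of $z_0$ and an integer $k_0$ such that $L_k$ is $\sigma_X(kz)$-stable with phase in $(0,1)$ for all $z\in U$ and $k\ge k_0$.*
3. *For every $z$ near $z_0$, there are infinitely many $k$ such that $L_k$ is $\sigma_X(kz)$-semistable with phase in $(0,1]$.*

*If $z_0$ lies outside a countable union of real algebraic curves depending on $\ell$, it suffices to assume (3) at $z=z_0$.*

Allowing any $\ell$ accommodates an arbitrary $B$-field in $N^1(X)_{\mathbb R}$, by rounding $kB$ to an integral class. The main step holds at every scale.

**Theorem B.** *If $L$ is a line bundle and $(c_1(L),z)\in\mathcal U$ has angle $\theta$, then*
$$\phi_z^-\big(\iota_*(L\otimes\det\mathcal N)\big)\ge1-\theta/\pi .$$

We do not treat angles $\theta\ge\pi$, or Kähler classes that are not proportional to rational ones.

**Method.** Theorem B is a Kodaira vanishing theorem for supercriticality, which Liu, Sheng and Yau [LSY] interpret as positivity of a formal bundle whose Chern roots are the *LYZ roots*. The numerical criterion (P) of §2.1 survives finite pullback, so we can solve the equation again on covers of $X$ inside a degenerating product of Tate curves. A Fourier–Mukai transform then produces vector bundles of bounded curvature. This curvature is confined to a set whose known convexity we reprove with the Hermitian matrix that encodes the roots in [LSY]. In the limit the bundles split almost everywhere into line bundles of known phase, and a counting argument excludes HN factors of smaller phase.

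The splitting is suggested by the Lagrangian multisections of mirror symmetry, as in the work of Leung–Yau–Zaslow and Fukaya. The count is modelled on Demailly's holomorphic Morse inequalities.

## 2. Preliminaries

### 2.1. LYZ roots

Put $P_j=\operatorname{Re}(\alpha+i\omega)^j-\cot\theta\operatorname{Im}(\alpha+i\omega)^j$, where $\theta\in(0,\pi)$ and $\int_XP_n=0$. The LYZ roots are
$$[\alpha]-\cot\tfrac{\theta+j\pi}{n-1}[\omega],\qquad 0\le j\le n-2.$$
Their elementary symmetric functions are $c_j=\binom{n-1}{j}[P_j]$. In the formulation of [LSY, §1], the theorem of Chu–Lee–Takahashi [CLT, Cor. 1.5], which builds on work of G. Chen, reads as follows.

**(P)** *On a projective manifold with any prescribed Kähler form $\omega$, the equation with angle $\theta$ is solvable if and only if $\int_Vc_j>0$ for all subvarieties $V$ of dimension $j$, $0<j<n$.*

By the projection formula, this condition is preserved under finite surjective pullback.

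For a Hermitian matrix $\beta$ with eigenvalues $\lambda_j$, set
$$\Theta_z(\beta)=\sum_j\arg(\lambda_j-\bar z),\qquad \Gamma_z(\theta)=\{\beta:\Theta_z(\beta)\le\theta\}.$$

**Lemma 2.1.** *For $0<\theta<\pi$, the set $\Gamma_z(\theta)$ is closed, convex, bounded below, and stable under adding positive semidefinite matrices.*

The convexity is due to Yuan. We derive it from the root matrix of [LSY].

*Proof.* Only convexity needs proof, and we may take $z=i$. Let $M$ have diagonal entries $-\cot\theta$, entries $-\cot\theta+i$ below the diagonal, and $-\cot\theta-i$ above it. By [LSY, §2.1], its principal minors of order $j$ equal $\operatorname{Re}i^j-\cot\theta\operatorname{Im}i^j$. Write $\lambda_j=\cot\psi_j$ with $0<\psi_j<\pi$. Expanding in principal minors, the $j$-th leading minor of $\operatorname{diag}(\lambda)+M$ is
$$\frac{\sin(\theta-\psi_1-\dots-\psi_j)}{\sin\theta\,\sin\psi_1\cdots\sin\psi_j}.$$
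Hence $\sum\psi_j<\theta$ if and only if $\operatorname{diag}(\lambda)+M>0$. This is a symmetric convex condition on $\lambda$. Take closures and apply Davis's theorem on convex spectral sets. ∎

### 2.2. Stability conditions

Let $E$ be an elliptic curve and $A=E^d$. We also write $H$ for the product principal polarization of $A$. Let $\varpi:A\to(\mathbb P^1)^d\to\mathbb P$ be the quotient by $(\mathbb Z/2)^d\rtimes S_d$, so that $\varpi^*H=2H$. We use the following results.

**(S1)** There is a continuous family $\sigma_A(z)$, $z\in\mathbb H$, with central charge $-\int e^{-zH}\operatorname{ch}$, for which skyscrapers are stable of phase $1$. It has the support property for the lattice of intersections of $\operatorname{ch}$ with products of fibre classes. Stability conditions for this lattice are determined by their central charge and the phase of skyscrapers. See [Liu], [LMPSZ, Thms. 1.1, 4.5] and [L+, Prop. 4.5].

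**(S2)** Semistability and phases for $\sigma_{\mathbb P}(z)$ are defined by applying $\varpi^*$ and using $\sigma_A(2z)$. Those for $\sigma_X(z)$ are defined by applying $\iota_*$. The latter is a stability condition once $\operatorname{Im}z$ exceeds a constant. See [Li] and [L+, Thm. 6.2].

**(S3)** The phases $\phi_z^\pm(F)$ and the logarithm of the mass of $F$ are Lipschitz in $z$ for the hyperbolic metric, uniformly in $F$ [CF, Thm. 2.4, Rem. 2.6]. Tensoring by $\mathcal O(H)$ takes $\sigma(z)$ to $\sigma(z+1)$.

**(S4)** For fixed $z$ and $T\in D^b(\mathbb P)$, one has $\dim\operatorname{Hom}(T,F)\le C_T\operatorname{mass}_z(F)$ for all $F$ [L+, Thm. 7.5].

The connected groups $A\times\operatorname{Pic}^0A$ and $\mathrm{PGL}_{d+1}$ preserve $\sigma_A$ and $\sigma_{\mathbb P}$, respectively [Po, Thm. 3.5.1]. Testing against skyscrapers shows that objects with positive phases lie in $D^{\le0}$. Consequently every sheaf has $\phi^+\le1$.

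**Lemma 2.2.**

(a) *A line bundle on $A$ whose first Chern class has matrix $\beta$ relative to $H$ is $\sigma_A(z)$-stable of phase $1-\Theta_z(\beta)/\pi$.*

(b) *If $u:A'\to A$ is the $d$-th power of an isogeny of elliptic curves of degree $m$, then $u^*$ and $u_*$ preserve semistability and phases between $\sigma_A(z)$ and $\sigma_{A'}(mz)$.*

(c) *The Fourier–Mukai transform $\Phi$ takes $\sigma_A(z)$-semistable objects of phase $\phi$ to $\sigma_A(-1/z)$-semistable objects of phase $\phi-d\arg(z)/\pi$.*

(d) *If $F$ is $\sigma_A(2z)$-semistable of phase $\phi$, the $\sigma_{\mathbb P}(z)$-phases of $\varpi_*F$ lie in $[\phi-C_d/\operatorname{Im}z,\ \phi]$.*

(e) *$\sigma_{\mathbb P}(z)$ does not depend on $E$.*

*Proof.* (a) Stability is proved in [FLZ]. The phase differs from the stated value by an even integer independent of $z$. Maps to and from shifted skyscrapers place the phase in $[1-d,1]$. Letting $\operatorname{Re}z\to\pm\infty$ shows that the integer is zero.

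(b) The objects $u^*u_*F$ and $u_*u^*F$ are sums of translates and of flat twists of $F$, respectively. So both functors induce stability conditions [Po, §2], and uniqueness identifies them. This is the argument of [Li, §5].

(c) We have $Z_{-1/z}(\Phi F)=z^{-d}Z_z(F)$. The assertion holds for skyscrapers by (a), so uniqueness applies.

(d) The left and right adjoints of $\varpi_*$ are $\varpi^*$ and $\varpi^*(-\otimes\mathcal O(d+1))$. Use (S2) and (S3).

(e) We follow [L+, Thm. 5.4]. Consider the descent of $\sigma_A(z)$ to $(\mathbb P^1)^d$, whose central charge is independent of $E$. Take $z=1+ia$ with $a$ small. By (a), the objects $\mathcal O(\epsilon)[d-\sum\epsilon_j]$, $\epsilon\in\{0,1\}^d$, have phases near $1$. They form a full Ext-exceptional collection, so they generate the heart of phases $(\frac12,\frac32]$. This gives independence at one value of $z$. Uniqueness of path lifting in Bridgeland's deformation theorem gives it for all $z$. ∎

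## 3. Reduction to Tate curves

Choose a Weierstrass family $\mathcal W\to S$ over a smooth affine curve which is smooth outside $0\in S$ and is the Tate family $\mathbb C^*/q^{\mathbb Z}$ near $0$. We freely replace $S$ by étale neighbourhoods of $0$. Let $\mathcal A\to S$ be the $d$-th fibre power. The quotient maps extend to a finite map $\varpi:\mathcal A\to\mathbb P\times S$.

For $q=e^{-2\pi\tau}\in(0,1)$, write
$$A_q=(\mathbb C^*)^d/q^{\mathbb Z^d},\qquad \zeta_j=e^{2\pi iw_j},\qquad w=\vartheta+i\tau x .$$
Thus $|\zeta_j|=q^{x_j}$, and $\omega_q=\frac i{2\tau}\sum dw_j\wedge d\bar w_j$ represents $H$. The *curvature matrices* of a Hermitian bundle on $A_q$ are the matrices, relative to $\omega_q$, of the forms $\langle\frac i{2\pi}F_\nabla e,e\rangle$ for unit vectors $e$.

**Theorem C.** *Let $z\in\mathbb Q(i)\cap\mathbb H$ and $0<\theta<\pi$. Let $\mathcal E$ be an algebraic vector bundle on $\mathcal A|_{S\setminus0}$. Assume:*

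1. *The phases and the numbers $H^{d-j}\operatorname{ch}_j$ of the $\sigma(z)$-HN factors of $\mathcal E_s$ are independent of $s$.*
2. *For a sequence $q\to0^+$, the bundles $\mathcal E_q$ have metrics whose curvature matrices lie in one compact subset of $\Gamma_z(\theta)$.*

*Then $\phi_z^-(\mathcal E_s)\ge1-\theta/\pi$.*

*Proof of Theorem B, assuming Theorem C.* By continuity, take $z=b+ia\in\mathbb Q(i)$. Twisting $L$ by $\mathcal O(cH)$ and adding $c$ to $z$, we may assume
$$b+a\cot\theta>0,\qquad \theta':=\theta+d\arg z<\pi .$$
Move $X$ by a general element of $\mathrm{PGL}_{d+1}$. By Kleiman's theorem, after shrinking $S$, the preimage $Y_s\subset A_s$ of $X$ is smooth for $s\ne0$. By adjunction,
$$\varpi_s^*\iota_*(L\otimes\det\mathcal N)=K_{Y_s}\otimes L .$$

Apply (P) on $Y_q$ with the Kähler form $2a\,\omega_q|_{Y_q}$. We obtain a metric on $L|_{Y_q}$ whose curvature eigenvalues relative to $\omega_q$ satisfy $\sum_{j\le n}\arg(\lambda_j-2\bar z)=\theta$. In particular $\lambda_j>2(b+a\cot\theta)>0$, so $L$ is ample. By Kodaira vanishing, the transforms $\mathcal E_s=\Phi(K_{Y_s}\otimes L)$ form an algebraic vector bundle. By Lemma 2.2(c,e), they satisfy hypothesis (1) for $z'=-1/(2z)$.

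We estimate the curvature of the $L^2$ metric, as for the Nahm transform. The fibre of $\mathcal E_q$ at $\xi$ is the kernel of $\bar\partial+\gamma_\xi\wedge$ on $L$-valued $(n,0)$-forms, where $\gamma_\xi=\pm\frac\pi\tau\sum\xi_jd\bar w_j$. So $\mathcal E_q$ is locally a holomorphic subbundle of a flat Hilbert bundle. Its curvature is minus the square of the second fundamental form.

In direction $\xi$, the second fundamental form sends a unit section $e$ to the minimal solution of the twisted equation $\bar\partial u=-\gamma_\xi\wedge e$. Hörmander's estimate therefore bounds the curvature matrix $\beta(e)$:
$$-\int_{Y_q}Q(y)\,|e|^2\le\beta(e)\le0 .$$
Here $Q(y)$ has eigenvalues $1/\lambda_1,\dots,1/\lambda_n$ on $T_yY_q$ and vanishes on its orthogonal complement. For $\lambda>0$ we have $\arg(-1/\lambda-\bar z')=\arg z+\arg(\lambda-2\bar z)$. Hence $\Theta_{z'}(-Q(y))=\theta'$.

By Lemma 2.1, $\beta(e)$ lies in the compact set $\Gamma_{z'}(\theta')\cap\{\beta\le0\}$. Theorem C gives $\phi^-_{z'}(\mathcal E_s)\ge1-\theta'/\pi$, and Lemma 2.2(c) finishes the proof. ∎

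## 4. Splitting almost everywhere

Assume hypothesis (2) of Theorem C, and let $R$ be the rank. All limits in $q$ are taken along a fixed nonprincipal ultrafilter on the sequence. "Almost all $q$" refers to this ultrafilter.

A holomorphic frame $(s_i)$ over $\{x\in\Omega\}$, with dual frame $(s_i^*)$, is an *$\epsilon$-frame of type $(v_i)$* if
$$|s_i|\le q^{v_i(x)-\epsilon},\qquad |s_i^*|\le q^{-v_i(x)-\epsilon}.$$

**Proposition 4.1.** *There are $C,\delta_0>0$ with the following properties. For each $x_0\in\mathbb R^d$ there are vectors $p_i\in\mathbb R^d$ and sections $s_1,\dots,s_R$ of the pullback of $\mathcal E_q$ to $(\mathbb C^*)^d$, forming a frame for $|x-x_0|\le\delta_0$ and almost all $q$. With $\xi=x-x_0$, they satisfy*
$$|s_i|\le q^{p_i\cdot\xi-C|\xi|^2-o(1)}\ \ \text{for all }\xi,\qquad |s_i^*|\le q^{-p_i\cdot\xi-C|\xi|^2-o(1)}\ \ \text{for }|\xi|\le\delta_0.\tag{1}$$

*For Lebesgue almost every $x_0$ there are also real symmetric $\beta_i\in\Gamma_z(\theta)$ with $|\beta_i|\le C$ such that the following holds. For each $\epsilon>0$, all small $\delta$, and almost all $q$, the frame is an $\epsilon\delta^2$-frame over $|\xi|\le\delta$ of type $v_i=p_i\cdot\xi+\frac12\xi^T\beta_i\xi$.*

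*Proof.* **Step 1: sections.** Put $w_0=i\tau x_0$ and $u=w-w_0$. In the coordinates $u/\sqrt\tau$ on the universal cover, the curvature is uniformly bounded. Apply the Ohsawa–Takegoshi theorem with a Gaussian weight, followed by the mean value inequality. Every unit vector $e$ at $w_0$ extends to a holomorphic section $\tilde s$ on $\mathbb C^d$ with $|\tilde s|\le Ce^{K|u|^2/\tau}$, for uniform constants $C,K$.

For $p\in[0,1]^d$, set
$$s^p(w)=\sum_{a\in\mathbb Z^d}e^{2\pi ip\cdot(u+a)-2K(u+a)\cdot(u+a)/\tau}\,\tilde s(w+a).$$
This section descends to $(\mathbb C^*)^d$, and
$$|s^p|\le\tau^Cq^{p\cdot\xi-C|\xi|^2},\qquad\int_{[0,1]^d}s^p(w_0)\,dp=e.$$
Apply this to an orthonormal basis. By multilinearity, some choice of slopes gives sections with $|s_1\wedge\dots\wedge s_R|(w_0)\ge1$. Let $p_i$ be the limits of the slopes. This proves the first bound in (1).

The same construction gives a section $s_0$ of $(\det\mathcal E_q)^{-1}$ with a slope $p_0$. The function $D=\langle s_0,s_1\wedge\dots\wedge s_R\rangle=\sum c_ae^{2\pi ia\cdot u}$ has $|D(w_0)|\ge1$. With $a_0=\sum_{i=0}^Rp_i$, Cauchy's estimates give $|c_a|\le q^{c|a-a_0|^2-o(1)}$ for a uniform $c>0$. Hence $a_0\in\mathbb Z^d$, and the corresponding monomial dominates on a uniform ball: $|D|\ge\frac12q^{a_0\cdot\xi}$ for $|\xi|\le\delta_0$. Cramer's rule gives the second bound in (1).

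**Step 2: the slopes are Lipschitz.** Let $\Sigma(x_0)$ be the multiset of the $p_i$ modulo $\mathbb Z^d$. Let $s_i',p_i'$ be the data at a nearby point $x_1$, and put $\rho=|x_0-x_1|$. Apply (1) and Cauchy's estimates to each Laurent monomial of $g_{ij}=\langle s_i',s_j^*\rangle$. Over $x_0$ this gives
$$|g_{ij}|\le q^{p_i'\cdot(x_0-x_1)+c\operatorname{dist}(p_i'-p_j,\mathbb Z^d)^2-C'\rho^2-o(1)} .$$
Applying (1) to the inverse matrix gives
$$|\det g|\ge q^{\sum_ip_i'\cdot(x_0-x_1)+C'\rho^2+o(1)} .$$
Expanding the determinant, we find a permutation matching $\Sigma(x_0)$ with $\Sigma(x_1)$ to within $C''\rho$. So $\Sigma$ is a Lipschitz multivalued map.

Almgren's Rademacher theorem [DS, Thm. 1.13] now applies. At almost every $x_0$ there are uniformly bounded matrices $B_i$, equal whenever $p_i\equiv p_j$, such that
$$\Sigma(x_0+\xi)=\{p_i+B_i\xi\}_i+o(|\xi|).\tag{2}$$

**Step 3: second-order bounds.** Fix such an $x_0$, and let
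$$f_i(x)=\lim\log_q\sup_\vartheta|s_i(\vartheta+i\tau x)| .$$
The function $\log|s_i|+C\tau|x|^2$ is plurisubharmonic. So the functions in this limit are uniformly semiconcave. By (1), they converge locally uniformly on $|\xi|<\delta_0$, and $f_i=p_i\cdot\xi+O(|\xi|^2)$. Semiconcavity then gives $\nabla f_i=p_i+O(|\xi|)$ wherever the gradient exists.

At such a point $x_1$, expand $s_i$ in the frame centred at $x_1$, and expand the coefficients in Laurent series. By Cauchy's estimates, only finitely many monomials contribute to the limit near $x_1$. By (1), $f_i$ is therefore, up to $O(|x-x_1|^2)$, the minimum of finitely many affine functions with slopes in $\Sigma(x_1)+\mathbb Z^d$. Thus $\nabla f_i(x_1)\in\Sigma(x_1)+\mathbb Z^d$.

Together with (2), this forces $\nabla f_i=p_i+B_i\xi+o(|\xi|)$ almost everywhere. Integration gives $f_i=v_i+o(|\xi|^2)$, where $\beta_i$ is the symmetric part of $B_i$. The same argument applies to $s_i^*$ and $-v_i$. This proves the frame bounds.

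**Step 4: positivity.** The form $\frac i{2\pi}\partial\bar\partial\log|s_i^*|^2$ dominates a curvature matrix of $\mathcal E_q$ at each point. Let $\Psi_q(x)$ be the average of $-\log_q|s_i^*|$ over $\vartheta$. By Lemma 2.1, its real Hessian lies in $\Gamma_z(\theta)$. We also have $|\Psi_q-v_i|\le\epsilon\delta^2$ on the ball of radius $\delta$. Averaging the Hessian against a bump function on that ball shows that $\beta_i$ is within $O(\epsilon)$ of $\Gamma_z(\theta)$. Let $\epsilon\to0$. ∎

## 5. Proof of Theorem C

### 5.1. Measuring a failure

Suppose $\phi^-(\mathcal E_s)<1-\theta/\pi$. Choose $\phi$ and $\eta>0$ such that
$$\max\{0,\phi^-(\mathcal E_s)\}<\phi,\qquad \phi+2\eta<1-\theta/\pi,\qquad\cot\pi\phi\in\mathbb Q,$$
and no HN phase of $\mathcal E_s$ lies in $\phi+\mathbb Z+[0,\eta]$. Pulling back by multiplication by an integer rescales $z$ and preserves the hypotheses. So by Lemma 2.2(d), we may assume that $\varpi_*$ lowers phases by at most $\eta$.

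Let $\mathcal B$ be the heart of $\sigma_{\mathbb P}(z/2)$ with phases in $(\phi-1,\phi]$. It is noetherian because the data are rational [AP, §5]. The additive function $\nu=-\operatorname{Im}(e^{-i\pi\phi}Z)$ is nonnegative on $\mathcal B$. Choose the integer $j_0\ge0$ with $\phi^-(\mathcal E_s)+j_0\in(\phi-1,\phi)$, and set
$$\mathsf H=H^{j_0}_{\mathcal B},\qquad h(F)=\nu(\mathsf H(F)).$$
The function $h$ is subadditive in triangles. For sheaves on thickened special fibres, we compute $\mathsf H$ and $h$ after pushing forward to $\mathbb P$.

We use the following results of Abramovich and Polishchuk [AP, §§2–3]. For smooth quasi-projective $T$, the heart $\mathcal B$ induces a noetherian heart on $D^b(\mathbb P\times T)$, local on $T$. Pushforward from a smooth closed subvariety of $T$ is exact, and restriction to it is right exact. An object with one fibre in $\mathcal B$ lies in the heart near that fibre.

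For a curve with local parameter $t$, the cohomology objects for this heart fit into exact sequences
$$0\to H^j(F)/t^N\to H^j(F/t^N)\to\ker\big(t^N\mid H^{j+1}(F)\big)\to0.\tag{3}$$
On objects supported at $t=0$, pushforward to $\mathbb P$ is exact.

### 5.2. Two estimates in rank one

From now on, call the Tate parameter $t$. Near $t=0$, the universal cover of $\mathcal W$ is a toric surface whose special fibre is an infinite chain of lines. Let $\widetilde{\mathcal A}$ be its $d$-th fibre power. Its special fibre is reduced, with components $T_x\cong(\mathbb P^1)^d$ indexed by $x\in\mathbb Z^d$. Their valuations satisfy
$$\operatorname{ord}_x(\zeta^at^b)=a\cdot x+b .$$
Two components meet exactly when $|x-x'|_\infty\le1$.

Put $\mathcal X_m=\widetilde{\mathcal A}/m\mathbb Z^d$ for $m\ge3$. Its smooth fibres are $A_{t^m}$. There are a finite étale map $r:\mathcal X_m\to\mathcal A$ and isogenies $p:A_{t^m}\to A_{t^{m^2}}$ given by $\zeta\mapsto\zeta^m$. These isogenies are algebraic over a punctured étale neighbourhood of $0$, and $\mathcal X_m$ is the corresponding normalization of $\mathcal A$.

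By Lemma 2.2(b), $r_*p^*$ preserves $\sigma(z)$-phases. It multiplies each number $H^{d-j}\operatorname{ch}_j$ by $m^d$. Hypothesis (1), our choice of $\eta$, and Grothendieck–Riemann–Roch therefore give
$$h(\varpi_*r_*p^*\mathcal E_s)=m^dh_0,\tag{4}$$
where $h_0>0$ is independent of $m$ and $s$.

For $f:\mathbb Z^d\to\mathbb R$, let $\mathcal O[f]$ be the sheaf of meromorphic functions on $\widetilde{\mathcal A}$ that are regular off the special fibre and satisfy $\operatorname{ord}_x\ge f(x)$.

**Lemma 5.1.** *Suppose $f\le f'$ have second differences bounded by $K$, and $f'-f$ is finitely supported. Then every shift of $\mathcal O[f]/\mathcal O[f']$ satisfies*
$$h\le C(K)\sum_x\big(\lceil f'(x)\rceil-\lceil f(x)\rceil\big).$$
*The same holds on $\mathcal X_m$ for such quotients glued by monomials and constants, with the sum taken over one period.*

*Proof.* Interpolate linearly from $f$ to $f'$, round up, and change one vertex by one unit at a time. The intermediate functions have second differences bounded by $K+4$. Each successive quotient is a sheaf on a single $T_x$. It is determined by the values on $x+\{-1,0,1\}^d$ modulo integral affine functions. Only finitely many sheaves occur, up to deck translation. ∎

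Let $\beta$ be a nondegenerate rational symmetric matrix with $\Theta_z(\beta)<\theta+\pi\eta$. Choose $e\ge3$ such that $e\beta$ has even integer entries. If $e\mid m$, then $\mathcal O[-\frac12x^T\beta x]$ descends by monomial gluing to a sheaf $\mathcal S_m$ on $\mathcal X_m$. On smooth fibres it is a line bundle with matrix $\beta$ relative to $r^*H$.

This sheaf is algebraic. Indeed, writing $e\beta/2$ as an integral combination of matrices $aa^T$ expresses its horizontal divisor class through pullbacks of torsion sections under the homomorphisms $\zeta^a$.

**Lemma 5.2.** *There is a constant $C_\beta$ such that $h(\mathcal S_m/t^N)\le C_\beta m^d$ for all $N$ and all multiples $m$ of $e$.*

*Proof.* The pushforward of $\mathcal S_m$ to $\mathcal X_e$ is the sum of $(m/e)^d$ twists of $\mathcal S_e$ by finite characters. Since $\beta$ is nondegenerate, each twist is a translate $g^*\mathcal S_e$ by a torsion point $g\in(\mathbb C^*)^d$. It suffices to bound $h(g^*\mathcal S_e/t^N)$ uniformly in $g$ and $N$.

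The smooth group scheme $G=(\mathcal W^{\rm sm})^d$ over $S$ acts on $\mathcal A$. Translating $r_*\mathcal S_e$ and applying $\varpi_*$ gives a family on $\mathbb P\times G$. By Lemma 2.2, its fibres over $t\ne0$ have phases in $(\phi,1]$, so they lie in $\mathcal B[1]$. Its truncation to degrees $\ge0$ is therefore supported on $t=0$, and is killed by some $t^{N_0}$.

Restrict to the torsion multisection through $g$, which is étale over $S$. By right exactness, the cohomology objects in degrees $\ge0$ are still killed by $t^{N_0}$. Then (3) gives
$$h(g^*\mathcal S_e/t^N)\le h(g^*\mathcal S_e/t^{N_0}).$$
Lemma 5.1 bounds the right side independently of $g$. ∎

### 5.3. Frames on the degeneration

Fix a small $\epsilon$ with $1/\epsilon\in4\mathbb Z$. Divide $\mathbb R^d/\mathbb Z^d$ into cubes of side $\delta$, and put $\rho=\epsilon\delta$. For $\delta$ sufficiently small and almost all $q$, Proposition 4.1 supplies two kinds of frames.

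- For each $y\in\rho\mathbb Z^d/\mathbb Z^d$, there is a frame of affine type over $y+[-2\rho,2\rho]^d$.
- Over each of a collection of *good* $\delta$-cubes, of total volume at least $1-\epsilon$, there is a frame of quadratic type.

Call these boxes $\Omega_\alpha$ and the types $(v_{\alpha i})$. All the frames are $\epsilon_0$-frames with $\epsilon_0=C_1\rho^2$, where $C_1$ is independent of $\epsilon$ and $\delta$. After a small perturbation, the types have rational coefficients, and the Hessians on good cubes satisfy the hypotheses of Lemma 5.2. All Hessians remain uniformly bounded.

We first put the frames in finite-dimensional spaces. Let $y$ be the centre of $\Omega_\alpha$, and let $l$ be large and divisible. The pullback of $\mathcal O(lH)$ to $(\mathbb C^*)^d$ has a monomial section $e_y$ of norm $q^{l|x-y|^2/2}$. Summing $s_ie_y$ and $e_y$ over $q^{\mathbb Z^d}$ gives sections
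$$\sigma_{\alpha i}\in H^0(A_q,\mathcal E_q(lH)),\qquad \sigma_{\alpha0}\in H^0(A_q,\mathcal O(lH)).$$
By (1), $\sigma_{\alpha i}/\sigma_{\alpha0}=s_i+O(q^{l/4-C})$ over $\Omega_\alpha$. So we may use these quotients as our frames, after doubling $C_1$. They have two properties:

- The sections $\sigma_{\alpha0}$ and $\sigma_{\alpha1}\wedge\dots\wedge\sigma_{\alpha R}$ do not vanish over $\Omega_\alpha$.
- The transition matrices satisfy $|g^{\alpha\alpha'}_{ij}|\le q^{v_{\alpha i}(x)-v_{\alpha'j}(x)-2\epsilon_0}$ on overlaps.

Neither property involves the Hermitian metrics. Lower each exponent by at most $\epsilon_0$ to make it a rational piecewise linear function. The set of $(q,\sigma)$ with the two properties is then definable in $\mathbb R_{\rm an}$. This is because the section spaces form algebraic bundles, and the uniformization is only used on relatively compact subsets of $\widetilde{\mathcal A}$.

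This definable set has points with arbitrarily small $q$. Definable choice and the convergent Puiseux expansion of definable functions [vdD] give sections, meromorphic in some $q^{1/m_0}$, with both properties for all small $q>0$.

Take $m$ large and divisible, put $q=t^{m^2}$, and pull these frames back by $p$. They become meromorphic sections $s_{\alpha i}$ of $p^*\mathcal E$ on $\mathcal X_m$. Set
$$V_{\alpha i}(x)=m^2v_{\alpha i}(x/m),\qquad c=\lceil3m^2\epsilon_0\rceil .$$
The Hessians are unchanged, and the affine parts are now integral.

Suppose $x\in m\Omega_\alpha$ is a vertex at distance greater than $2$ from the boundary. Then $(s_{\alpha i})$ is a frame near $T_x$ off the special fibre. Otherwise a horizontal zero divisor would meet $T_x$. The function $t$ is open on that divisor, so there would be forbidden zeros with $t>0$.

Define
$$\operatorname{val}^\alpha_x\Big(\sum_i g_is_{\alpha i}\Big)=\min_i\big(\operatorname{ord}_xg_i+V_{\alpha i}(x)\big).$$
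Evaluate the transition bounds at $\zeta=t^xu$ for general $u\in(S^1)^d$. On overlaps this gives
$$|\operatorname{val}_x^\alpha-\operatorname{val}_x^{\alpha'}|\le c.\tag{5}$$

### 5.4. The count

At each vertex choose one of these valuations and call it $\operatorname{val}_x$. For a function $\chi$ on $\mathbb Z^d/m\mathbb Z^d$, the conditions $\operatorname{val}_x\ge\chi(x)$ define a coherent extension $\mathcal F(\chi)$ of $p^*\mathcal E$. It lies between two $t$-power multiples of a fixed reflexive algebraic extension, so it is algebraic by GAGA. Put
$$\mathcal F=\mathcal F(0),\qquad J=4^d+1,\qquad N=(2J+1)c .$$
We estimate $I=\nu\big(t^{2cJ}\mathsf H(\mathcal F/t^N)\big)$ in two ways.

**Lower bound.** Let $Q$ be the torsion-free quotient of $H^{j_0}(\varpi_*r_*\mathcal F)$ in the heart over $S$. For general $s$, all cohomology objects are torsion-free near $s$, so they commute with restriction to $s$. The classes of the fibres of $Q$ are constant. Hence (4) gives $\nu(Q/tQ)=m^dh_0$.

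By (3), $t^{2cJ}Q/t^NQ$ is a subquotient of $t^{2cJ}\mathsf H(\mathcal F/t^N)$. It is filtered by $c$ copies of $Q/tQ$. Therefore
$$I\ge c\,m^dh_0.\tag{6}$$

**Upper bound.** Rescale a fixed smooth partition of unity to obtain functions $\psi_y$, $y\in\rho\mathbb Z^d/\mathbb Z^d$, supported in $|x-y|_\infty<\rho$. Give $y$ colour $0$ if $y+[-2\rho,2\rho]^d$ lies in a good cube. Colour the other points $1,\dots,J-1$ according to $y/\rho$ modulo $4$. They form a fraction $O(\epsilon)$ of all the points. Put
$$\chi_j(x)=N\sum_{\operatorname{colour}(y)<j}\psi_y(x/m),\qquad 0\le j\le J .$$
Since $N=O(m^2\rho^2)$, the second differences of $\chi_j$ are bounded independently of $\epsilon,\delta,m$.

The sheaf $\mathcal F/t^N$ is filtered by the $J$ layers $\mathcal F(\chi_j)/\mathcal F(\chi_{j+1})$. Each layer is a direct sum of pieces with disjoint supports. There is one piece for each good cube if $j=0$, and one for each point of colour $j$ otherwise. By (5), multiplication by $t^{2c}$ on the piece belonging to $\Omega_\alpha$ factors through
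$$\mathcal L_\alpha=\bigoplus_i\mathcal O[\chi_j-V_{\alpha i}]\big/\mathcal O[\chi_{j+1}-V_{\alpha i}].$$

For an exact sequence $Q_1\to Q_2\to Q_3$ in $\mathcal B$ commuting with $t$, one has
$$\nu(t^{a+b}Q_2)\le\nu(t^aQ_1)+\nu(t^bQ_3).$$
To see this, filter $t^bQ_2$ by its intersection with the image of $Q_1$ and apply $t^a$. Using this inequality on the layers gives
$$I\le\sum_\alpha h(\mathcal L_\alpha).$$

The pieces of nonzero colour involve $O(\epsilon m^d)$ vertices in total. By Lemma 5.1, they contribute $O(\epsilon Nm^d)$.

Now consider a good cube. A summand $\mathcal O[-V]/\mathcal O[\chi_1-V]$ is supported away from its boundary. We may therefore identify opposite faces and regard it as a sheaf on $\mathcal X_{m\delta}$, without changing its pushforward to $\mathbb P$. There it is a quotient of $\mathcal S_{m\delta}/t^N$, formed with the Hessian $\beta$ of $V$. The kernel is $\mathcal O[\chi_1-V]/\mathcal O[N-V]$.

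This kernel involves only the $O(\epsilon(m\delta)^d)$ vertices near the boundary of the cube. Lemmas 5.1 and 5.2 bound the contribution of the summand by $(C_\beta+O(\epsilon N))(m\delta)^d$.

Adding these estimates and using (6), we obtain
$$c\,h_0\le C_2\,\epsilon\,(2J+1)c+C_3 .$$
Here $C_2$ is independent of $\epsilon,\delta,m$. The constant $C_3$ depends on the finitely many Hessians, but not on $m$. Letting $m\to\infty$ sends $c\to\infty$, so $h_0\le C_2(2J+1)\epsilon$. For small $\epsilon$ this contradicts $h_0>0$. Theorems C and B are proved. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *Let $z$ range over a compact subset of $\mathbb H$. There is $c>0$ such that, for large $k$, every $F\in D^{\le0}(X)$ with $\operatorname{Supp}\mathcal H^0(F)=X$ satisfies $\operatorname{mass}_{kz}(F)\ge ck^n$.*

*Proof.* The bound (S4) also holds for $\sigma_A(z_1)$, where $z_1$ is fixed with large imaginary part. Indeed, for semistable $G$, Lemma 2.2(d) and the support property give $\operatorname{mass}(\varpi_*G)\le C|Z(G)|$. Adjunction then gives the bound for the objects $\varpi^*T$, and these generate $D^b(A)$ as a thick subcategory.

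Put $m=\lfloor\sqrt k\rfloor$ and $F'=[m]_*\varpi^*\iota_*F$. By Lemma 2.2(b) and (S3),
$$\operatorname{mass}_{z_1}(F')\le C\operatorname{mass}_{kz}(F).$$
Let $W\subset A$ be a general translate of a fixed smooth complete intersection of $n$ ample divisors. Then $[m]^{-1}W$ meets $\varpi^{-1}X$ in a finite set of at least $m^{2n}$ points. The derived dual of $\mathcal O_W$ is a line bundle on $W$ placed in degree $n$. Hence
$$\dim\operatorname{Hom}(\mathcal O_W,F'[n])=\operatorname{length}\big(\mathcal H^0(F')\otimes\mathcal O_W\big)\ge m^{2n}.$$
By translation invariance, the constant in the mass–Hom bound does not depend on the translate. ∎

For a subvariety $V$ of dimension $j$, put $p_V(z)=\frac1{j!}\int_V(\ell-zH)^j$. This polynomial has degree exactly $j$, and
$$k^{-j}Z_{kz}(L_k\otimes\mathcal O_V)\longrightarrow-p_V(z).\tag{7}$$

**(1) implies (2).** Choose a small closed disc $U$ about $z_0$ with $\{\ell\}\times U\subset\mathcal U$. By (S3), we may assume that phases vary by less than $1/4$ over $kU$, for all $k$. Put $\phi(z)=1-\theta(\ell,z)/\pi$. Theorem B applied to $L_k\otimes(\det\mathcal N)^{-1}$, together with (7), gives uniformly on $U$
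$$\phi^-_{kz}(L_k)\ge\phi(z)-o(1),\qquad\tfrac1\pi\arg Z_{kz}(L_k)=\phi(z)+o(1).\tag{8}$$
In particular, $L_k$ lies in the heart of phases $(0,1]$.

If (2) fails, there are $k\to\infty$ and $z_k\to z_0$ such that $L_k$ is not stable at $kz_k$. Take an exact sequence in that heart,
$$0\to F_k\to L_k\to G_k\to0,$$
where $G_k$ is stable of phase $\phi^-(L_k)$ and $F_k\ne0$. Then $\phi^-(F_k)\ge\phi(G_k)$.

Throughout $kU$, the phases of $G_k$ lie in an interval of length less than $1/2$, and are smaller than those of $F_k[1]$. So $Z_{kz}(G_k)\neq0$ and $\phi^-_{kz}(G_k)\ge\phi^-_{kz}(L_k)$. By (8), the harmonic function
$$u_k(z)=\arg\frac{Z_{kz}(G_k)}{Z_{kz}(L_k)}$$
satisfies $u_k\ge-o(1)$ on $U$. It also satisfies $u_k(z_k)\le0$. Harnack's inequality gives $u_k\to0$ locally uniformly in the interior of $U$.

Put $r_k=|Z_{kz_k}(G_k)/Z_{kz_k}(L_k)|$. It follows that
$$\frac{Z_{kz}(G_k)}{r_kk^n}\longrightarrow-p_X(z)$$
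near $z_0$. These are polynomials of degree at most $n$. Comparing leading coefficients gives $\operatorname{rk}(G_k)/r_k\to1$. Ranks are integers, so $r_k\ge1-o(1)$.

On the other hand, $\operatorname{Im}Z_{kz_k}(F_k)\ge0$ gives $r_k\le1+o(1)$. Hence $Z_{kz_k}(F_k)=o(k^n)$. The phases of $F_k$ lie in $[\phi(z_0)-o(1),1]$, an interval whose length stays uniformly below $1$. So its mass is also $o(k^n)$.

But $F_k\in D^{\le0}$ maps nontrivially to the line bundle $L_k$. Thus $\mathcal H^0(F_k)$ has full support, contradicting Lemma 6.1.

**(2) implies (3).** This is immediate.

**(3) implies (1).** Let $U$ be an open disc about $z_0$ on which (3) holds. By (7), $\operatorname{Im}(-p_X)\ge0$ on $U$. The open mapping theorem makes this inequality strict. We can therefore write
$$\overline{p_X(z)}=|p_X(z)|e^{i\theta(z)},\qquad 0<\theta(z)<\pi.$$
Along the semistable subsequence, the phase of $L_k$ tends to $1-\theta(z)/\pi$.

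Let $V$ be a subvariety of dimension $j$, $0<j<n$. In $D^b(X)$, the sheaf $\mathcal O_V$ is a direct summand of a sufficiently long truncation of a resolution by sums of bundles $\mathcal O(-cH)$. By (S3), the phases of $L_k\otimes\mathcal O_V$ therefore lie in $[1-\theta(z)/\pi-o(1),\,1]$. Then (7) gives
$$\operatorname{Im}(p_V/p_X)\ge0\quad\text{on }U.$$
The quotient is nonconstant because the degrees differ. So this inequality is strict as well.

For $\alpha=\ell-bH$ and $\omega=aH$, the number $\operatorname{Im}(p_V/p_X)$ is a positive multiple of $\int_VP_j$. Also $\int_XP_n=0$. Thus the LYZ roots are Chern positive, and (P) gives (1).

Finally, the weak inequalities at $z_0$ used semistability only at $z_0$. They are automatically strict outside the zero sets of $\operatorname{Im}p_X$ and $\operatorname{Im}(p_V\overline{p_X})$. These are countably many nonzero real polynomials, which proves the last assertion. ∎
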